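\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,theorem}

\newcommand{\qed}{\hspace*{\fill}$\Box$}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\spn}{\mathrm{span}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof. ]{\noindent {\bf #1 }}{\qed\medskip}

\begin{document}

\title{A 2-Approximation for Capacitated Vehicle Routing\\ via $s$-$t$ Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the metric Capacitated Vehicle Routing Problem (CVRP). For unit
demands and for splittable demands, the classical tour partitioning algorithm
has an approximation factor of $\frac52$, which [Blauth, Traub, and Vygen,
Math.\ Program.\ 2023] lowered by about $\frac1{3000}$. We give a deterministic
polynomial-time $2$-approximation algorithm for both cases. For unsplittable
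demands we obtain the factor $2+\ln2+\varepsilon<2.7$, compared with about $3.2$
before.

Our starting point is a bound from the $s$-$t$ path TSP: to turn a tree into an
$s$-$t$ walk, the edges of its $s$-$t$ path need not be doubled. We show how to
collect this saving on arbitrarily many paths with unknown end vertices, by
solving one weighted linear matroid parity problem. The outcome is a Hamiltonian
tour whose cost is at most twice the CVRP optimum \emph{minus} the radial lower
bound. The same tool improves the factor for the min-max $k$-TSP from $\frac52$
to $2.425+\varepsilon$.
\end{abstract}

\section{Introduction}

The metric $s$-$t$ path Traveling Salesman Problem (TSP) asks for a cheapest
Hamiltonian path between two given vertices. Hoogeveen \cite{Hoo91} obtained the
approximation factor $\frac53$, An, Kleinberg, and Shmoys \cite{AKS12} improved
it to $\frac{1+\sqrt5}2$, and Seb\H{o} \cite{Seb13} to $\frac85$. Gao
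\cite{Gao15} unified the last two analyses, and exhibited obstructions to two
natural ways of choosing a cheap tree whose parity correction is also cheap.
The factor $\frac32$ was later reached by Zenklusen \cite{Zen19}, and the path
version is now known to be as approximable as the TSP, up to an arbitrarily
small loss \cite{TVZ22}. In this paper we take up the question of choosing such
a tree in the setting of many vehicles, where the known factors have stayed far
above $\frac32$. We do not address the integrality ratio of the path LP, which
is also discussed in \cite{Gao15}.

In the \emph{Capacitated Vehicle Routing Problem} (CVRP) of Dantzig and Ramser
\cite{DR59}, clients in a metric space have demands, and these are to be
delivered from a depot by tours of bounded load and minimum total cost. The
standard algorithm, due to Haimovich and Rinnooy Kan \cite{HR85} and Altinkemer
and Gavish \cite{AG87,AG90}, cuts a Hamiltonian tour into pieces. For unit or
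splittable demands, the cutting costs at most the \emph{radial lower bound} $R$,
which is at most the optimum $\OPT$. For unsplittable demands it costs at most
$2R$. With Christofides' tour \cite{Chr76} one gets the factors $\frac52$ and
$\frac72$.

For unbounded capacity these factors stood for more than thirty years. Blauth,
Traub, and Vygen \cite{BTV23} lowered them by about $\frac1{3000}$ and
$\frac1{1500}$, by finding a good Hamiltonian tour when $R$ is very close to
$\OPT$. Friggstad, Mousavi, Rahgoshay, and Salavatipour \cite{FMRS22} reduced the
factor for unsplittable demands to $\frac52+\ln2+\varepsilon\approx3.2$. For unit
demands and capacity $Q$, Zhao and Xiao \cite{ZX22} obtained
$\frac52-\Theta(1/\sqrt Q)$. Using the tour of Karlin, Klein, and Oveis Gharan
\cite{KKO21} changes these numbers only by a tiny amount. Our main result is the
following.

\begin{theorem}\label{thm:main}
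There are deterministic polynomial-time algorithms for the metric CVRP with
approximation factor
\begin{itemize}
\item[(i)] $2-\frac1Q$ for unit demands, where the capacity $Q$ is part of the input;
\item[(ii)] $2$ for splittable demands;
\item[(iii)] $2+\ln2+\varepsilon$ for unsplittable demands, for every fixed $\varepsilon>0$.
\end{itemize}
\end{theorem}

We keep the known ways of cutting a tour, and change the tour. We compute a
Hamiltonian tour of cost at most
\[
2\,\OPT-R,
\]
so that the saving on the tour pays for the cutting. In \cite{BTV23}, a tour of
cost $(1+f(\varepsilon))\OPT$ is found when $R\ge(1-\varepsilon)\OPT$, for a
function $f$ with $f(\varepsilon)\to0$ as $\varepsilon\to0$. Our bound gives
$f(\varepsilon)=\varepsilon$ on the whole range.

The construction rests on a fact that is central to Seb\H{o}'s analysis, see
\cite{Seb13} and \cite[Section 3.2]{Gao15}. If $P$ is the $s$-$t$ path in a tree
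$J$, then $J\setminus P$ corrects the parities of $J$. Cut each optimal tour
open next to its farthest client. This leaves two paths, each of which has to
travel all the way back to the depot. We relax each of these paths to a tree with
two marked vertices $s$ and $t$, and apply the fact to each tree. There are two
difficulties. The number and the positions of the marked vertices are unknown,
and the far ends have to come in pairs, so that the walks close up again.
Matroid parity handles both exactly.

Several ingredients come from earlier work. The idea of cutting optimal tours at
their farthest clients, and measuring the detour of the two halves, is from
\cite{BTV23}; a similar measure of detour is used in \cite{FS14}. Forests that
join prescribed depots to terminals were computed by matroid intersection in
\cite{BR12}, and encodings of disjoint paths by matroid parity go back to
Lov\'asz \cite{Lov80}. Our contribution is the weighted formulation in
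Section~\ref{sec:lines}, in which the paired end vertices are chosen by the
optimization itself, together with the resulting bound.

We give a second application. In the \emph{min-max $k$-TSP}, at most $k$ tours
through a depot must visit all clients, and the cost of the most expensive tour
is minimized. Frederickson, Hecht, and Kim \cite{FHK78} gave the factor
$\frac52-\frac1k$. For unbounded $k$, we know of no improvement other than the
one inherited from \cite{KKO21}.

\begin{theorem}\label{thm:minmax}
For every fixed $\varepsilon>0$, there is a deterministic polynomial-time
$(2.425+\varepsilon)$-approximation algorithm for the metric min-max $k$-TSP,
where $k$ is part of the input.
\end{theorem}

Section~\ref{sec:pre} collects definitions and basic facts. The Hamiltonian tour
is constructed in Section~\ref{sec:tour}. Theorems~\ref{thm:main}
and~\ref{thm:minmax} are proved in Sections~\ref{sec:cvrp}
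and~\ref{sec:minmax}. Section~\ref{sec:tight} contains a tight example for the
unit-demand algorithm.

\section{Preliminaries}\label{sec:pre}

Let $V$ be a set of $n\ge1$ \emph{clients}, and let $r\notin V$ be the
\emph{depot}. The complete graph on $V\cup\{r\}$ has nonnegative rational edge
costs $c$ that satisfy the triangle inequality. We put $c(v,v)=0$. The
\emph{depth} of $v$ is $d(v)=c(r,v)$; thus $d(r)=0$ and
$|d(u)-d(v)|\le c(u,v)$. The cost $c(W)$ of a walk or subgraph $W$ is the sum
of its edge costs, counted with multiplicity.

A \emph{tour} is a closed walk $C=(r,v_1,\dots,v_m,r)$, where $m\ge1$ and
$v_1,\dots,v_m$ are distinct clients. It is \emph{Hamiltonian} if $m=n$. A
\emph{cover} is a finite family $\mathcal C$ of tours such that every client is
on at least one of them. Closed walks through $r$ that together visit all
clients can be concatenated and shortcut to a Hamiltonian tour of no greater
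cost.

\subsection{The span of a tour}

The \emph{span} of a tour $C$ is
\[
\spn(C)=\max\{\,d(u)+c(u,v)+d(v):\ (u,v)\text{ is an edge of }C\,\}.
\]

\begin{lemma}\label{lem:span}
Let $C$ be a tour.
\begin{itemize}
\item[(i)] $2d(v)\le\spn(C)\le c(C)$ for every client $v$ on $C$.
\item[(ii)] If the tour $C'$ arises from $C$ by shortcutting one client, then
$2c(C')-\spn(C')\le2c(C)-\spn(C)$.
\end{itemize}
\end{lemma}
\begin{proof}
For an edge $(u,v)$ of $C$ we have $d(u)+c(u,v)\ge d(v)$. Moreover, deleting
this edge leaves a path from $u$ to $r$ and a path from $v$ to $r$. These two
observations give (i).

For (ii), let the edges $(u,v),(v,w)$ be replaced by $(u,w)$, and put
$\Delta=c(u,v)+c(v,w)-c(u,w)\ge0$. Then
\[
d(u)+c(u,v)+d(v)\le d(u)+c(u,v)+c(v,w)+d(w)=d(u)+c(u,w)+d(w)+\Delta,
\]
and the same bound holds for the edge $(v,w)$. Hence
$\spn(C)\le\spn(C')+\Delta$, while $c(C)=c(C')+\Delta$.
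\end{proof}

\subsection{Vehicle routing and the radial lower bound}

In the CVRP, each client $v$ has a rational demand $q_v>0$, and the vehicle
capacity is scaled to $1$. A solution is a cover $\mathcal C$ together with
amounts $q_{C,v}\ge0$ for the clients $v$ on each tour $C\in\mathcal C$, such
that $\sum_vq_{C,v}\le1$ for every $C$ and $\sum_Cq_{C,v}=q_v$ for every $v$. Its
cost is $\sum_Cc(C)$. This is the \emph{splittable} version. In the
\emph{unsplittable} version, $q_v\le1$ and each client is served by a single
tour. The \emph{unit-demand} version is the unsplittable version with
$q_v=\frac1Q$ for all $v$, where $Q$ is a positive integer. In each version,
$\OPT$ denotes the optimal cost. Let
\[
R(X)=\sum_{v\in X}2q_v\,d(v)\quad\text{for }X\subseteq V,\qquad R=R(V).
\]
The next lemma is the radial lower bound of \cite{HR85}, with its intermediate
term made explicit.

\begin{lemma}\label{lem:radial}
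Every solution $\mathcal C$ satisfies
$R\le\sum_{C\in\mathcal C}\spn(C)\le\sum_{C\in\mathcal C}c(C)$.
\end{lemma}
\begin{proof}
We have $R=\sum_C\sum_vq_{C,v}\cdot2d(v)$. Now use $\sum_vq_{C,v}\le1$ and
Lemma~\ref{lem:span}(i).
\end{proof}

\subsection{Trees and $s$-$t$ walks}

\begin{lemma}\label{lem:tree}
Let $J$ be a tree, and let $s,t$ be vertices of $J$, possibly equal. One can find
an $s$-$t$ walk that visits every vertex of $J$ and has cost at most
$2c(J)-c(s,t)$.
\end{lemma}

This fact is well known; we include its short proof.
\medskip

\begin{proof}
Let $P$ be the $s$-$t$ path in $J$, and double the edges of $J\setminus P$. The
resulting multigraph is connected. Its odd-degree vertices are $s$ and $t$ if
$s\ne t$, and it has none otherwise. So it has an Eulerian $s$-$t$ walk, of cost
$2c(J)-c(P)\le2c(J)-c(s,t)$.
\end{proof}

\subsection{Linear matroid parity}

Consider a matrix over $\mathrm{GF}(2)$ whose columns are partitioned into
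pairs, called \emph{lines}. The same vector may occur as several columns. Each
line has a rational weight, which may be negative. A \emph{parity base} is a set
of lines whose columns form a basis of the column space.

\begin{theorem}[Iwata and Kobayashi \cite{IK22}]\label{thm:IK}
If a parity base exists, then one of minimum total weight can be found in
deterministic polynomial time.
\end{theorem}

We also need the standard description of the bases of a graphic matroid.

\begin{lemma}\label{lem:basis}
Let $a_v$, $v\in V$, be the unit vectors of $\mathrm{GF}(2)^V$. Let $F$ be a set
of edges between clients, and let $S$ be a multiset of clients. The vectors
$a_u+a_v$ for $(u,v)\in F$ and $a_v$ for $v\in S$ form a basis if and only if
$(V,F)$ is a forest in which every component contains exactly one element of $S$,
counted with multiplicity.
\end{lemma}
\begin{proof}
Add a new vertex, with one edge to $v$ for each occurrence of $v$ in $S$. The
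given vectors are the columns of the incidence matrix of the resulting multigraph,
with the row of the new vertex deleted. They form a basis exactly when this
multigraph is a spanning tree.
\end{proof}

\section{A Hamiltonian tour from matroid parity}\label{sec:tour}

In this section we prove our main tool. Its statement involves no demands or
capacities, and the algorithm is not given the cover $\mathcal C$.

\begin{theorem}\label{thm:tour}
In deterministic polynomial time one can compute a Hamiltonian tour $H$ such that,
for every cover $\mathcal C$,
\[
c(H)\le\sum_{C\in\mathcal C}\bigl(2c(C)-\spn(C)\bigr).
\]
\end{theorem}

\subsection{The lines and their weights}\label{sec:lines}

We work in $\mathrm{GF}(2)^V\oplus\mathrm{GF}(2)^V$. The unit vectors of the first
summand are denoted by $a_v$, and those of the second by $b_v$. There are three
lines for each unordered pair $\{u,v\}$ of distinct clients, and one line for
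each client $v$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}
\hline
Line & Columns & Weight\\
\hline
edge line of $\{u,v\}$ & $a_u+a_v,\ \ b_u+b_v$ & $2c(u,v)$\\
turn line of $\{u,v\}$ & $a_u,\ \ a_v$ & $c(u,v)-d(u)-d(v)$\\
depot line of $\{u,v\}$ & $b_u,\ \ b_v$ & $2d(u)+2d(v)$\\
single line of $v$ & $a_v,\ \ b_v$ & $2d(v)$\\
\hline
\end{tabular}
\end{center}

The matrix has $2n$ rows and $O(n^2)$ columns. The columns of the single lines
form a basis of the whole space, so a parity base exists.

Let $B$ be a set of lines, with total weight $w(B)$. Let $F_B$ be the set of
edges whose edge lines belong to $B$. Each occurrence of the column $a_v$ in a
turn line or single line of $B$ is called a \emph{source} at $v$. Each occurrence
of $b_v$ in a depot line or single line of $B$ is called a \emph{sink} at $v$.

\begin{lemma}\label{lem:structure}
$B$ is a parity base if and only if $(V,F_B)$ is a forest in which every
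component has exactly one source and exactly one sink.
\end{lemma}
\begin{proof}
Each column lies in one of the two summands. So the columns of $B$ form a basis
if and only if, for each summand, those lying in it form a basis of it. Apply
Lemma~\ref{lem:basis} to $F_B$ and the sources, and then to $F_B$ and the sinks.
\end{proof}

\subsection{From a cover to a parity base}

\begin{lemma}\label{lem:upper}
For every cover $\mathcal C$, there is a parity base $B$ with
$w(B)\le\sum_{C\in\mathcal C}\bigl(2c(C)-\spn(C)\bigr)$.
\end{lemma}
\begin{proof}
While some client lies on two tours, remove it from one of them. If this tour has
other clients, then the right-hand side does not increase, by
Lemma~\ref{lem:span}(ii). Otherwise we discard the tour, whose term is nonnegative
by Lemma~\ref{lem:span}(i). Thus we may assume that every client lies on exactly
one tour. We now choose lines for each tour $C=(r,v_1,\dots,v_m,r)$.

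If $m=1$, we choose the single line of $v_1$. Its weight is
$2d(v_1)=2c(C)-\spn(C)$.

Suppose that $m\ge2$. In the definition of the span, the edge $(r,v_1)$ has value
$2d(v_1)$, which is at most the value of $(v_1,v_2)$. The same holds at the other
end of the tour. Hence the span is attained by an edge $(v_i,v_{i+1})$ with
$1\le i<m$. We choose
\begin{itemize}
\item the turn line of $\{v_i,v_{i+1}\}$,
\item the depot line of $\{v_1,v_m\}$, and
\item the edge lines of $\{v_j,v_{j+1}\}$ for $1\le j<m$, $j\ne i$.
\end{itemize}
The depot line and the edge lines have total weight $2c(C)-2c(v_i,v_{i+1})$.
Together with the turn line, the weight is
\[
2c(C)-\bigl(d(v_i)+c(v_i,v_{i+1})+d(v_{i+1})\bigr)=2c(C)-\spn(C).
\]
The chosen edges form two paths, each of which may be a single vertex. The path
$v_1,\dots,v_i$ has its source at $v_i$ and its sink at $v_1$. The path
$v_{i+1},\dots,v_m$ has its source at $v_{i+1}$ and its sink at $v_m$.

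The tours partition $V$. By Lemma~\ref{lem:structure}, the lines chosen for all
the tours form a parity base.
\end{proof}

\subsection{From a parity base to a Hamiltonian tour}

In an arbitrary parity base, the components need not be paths. Also, the turn
lines and the depot lines may pair the components in different ways. Neither of
these causes any loss.

\begin{lemma}\label{lem:lower}
Given a parity base $B$, one can compute in polynomial time a Hamiltonian tour of
cost at most $w(B)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:structure}, every component $J$ of $(V,F_B)$ is a tree with one
source, at a vertex $s_J$, and one sink, at a vertex $t_J$.

Suppose that the source or the sink of $J$ comes from the single line of a client
$v$. Then both do. We go from $r$ to $v$, traverse every edge of $J$ twice, and
return to $r$. This closed walk costs $2c(J)+2d(v)$, which is the weight of the
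single line plus that of the edge lines of $J$.

Let $\mathcal J$ be the set of the remaining components. Their sources come from
turn lines, and their sinks come from depot lines. The two sources of a turn line
lie in different components, because no component has two sources. Hence the turn
lines of $B$ define a partition $\mathcal M$ of $\mathcal J$ into pairs. The
lines that we have not yet accounted for have total weight
\begin{equation}\label{eq:rest}
\sum_{J\in\mathcal J}\bigl(2c(J)+2d(t_J)-d(s_J)\bigr)
+\sum_{\{J,J'\}\in\mathcal M}c(s_J,s_{J'}).
\end{equation}

For $J\in\mathcal J$, let $W_J$ be the $s_J$-$t_J$ walk of Lemma~\ref{lem:tree},
followed by the edge $(t_J,r)$. Since $c(s_J,t_J)\ge d(s_J)-d(t_J)$,
\begin{equation}\label{eq:walk}
c(W_J)\le2c(J)-c(s_J,t_J)+d(t_J)\le2c(J)+2d(t_J)-d(s_J).
\end{equation}
For each pair $\{J,J'\}\in\mathcal M$, we follow $W_J$ backwards from $r$ to
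$s_J$, take the edge $(s_J,s_{J'})$, and follow $W_{J'}$ to $r$. By
(\ref{eq:walk}), these closed walks together cost at most (\ref{eq:rest}).

We now have closed walks through $r$ that visit all clients, of total cost at
most $w(B)$. Concatenate them and shortcut.
\end{proof}

\noindent\textbf{Parity tour algorithm.}
Build the lines of Section~\ref{sec:lines}. Compute a minimum-weight parity base
$B^*$ by Theorem~\ref{thm:IK}. Return the Hamiltonian tour $H$ that
Lemma~\ref{lem:lower} constructs from $B^*$.
\medskip

\begin{proof}[Proof of Theorem \ref{thm:tour}. ]
We have $c(H)\le w(B^*)$, and Lemma~\ref{lem:upper} bounds $w(B^*)$ for every
cover.
\end{proof}

\section{Capacitated vehicle routing}\label{sec:cvrp}

Apply Theorem~\ref{thm:tour} and Lemma~\ref{lem:radial} to an optimal solution.
This gives the bound announced in the introduction.

\begin{corollary}\label{cor:key}
In each of the three versions of the CVRP, the parity tour algorithm returns a
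Hamiltonian tour $H$ with $c(H)\le2\,\OPT-R$.
\end{corollary}

Throughout this section, $H=(r,v_1,\dots,v_n,r)$ is this tour. It remains to cut
$H$ into feasible tours. The methods in Sections~\ref{sec:unit}
and~\ref{sec:split} are those of \cite{HR85,AG87,AG90}, and the method in
Section~\ref{sec:unsplit} is that of \cite{FMRS22}. We give the proofs, since we
need the exact dependence on $c(H)$ and $R$.

\subsection{Unit demands}\label{sec:unit}

\begin{proof}[Proof of Theorem \ref{thm:main}(i). ]
We may assume $Q\le n$, since replacing a larger $Q$ by $n$ does not change the
feasible solutions. Consider an offset $i\in\{0,\dots,Q-1\}$. For every $j$ with
$1\le j<n$ and $j\equiv i\pmod Q$, replace the edge $(v_j,v_{j+1})$ by the edges
$(v_j,r)$ and $(r,v_{j+1})$. This cuts $H$ into tours with at most $Q$ clients
each. We return the best of these $Q$ solutions. Their average cost is
\[
c(H)+\frac1Q\sum_{j=1}^{n-1}\bigl(d(v_j)+d(v_{j+1})-c(v_j,v_{j+1})\bigr)
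=c(H)+\frac1Q\Bigl(\sum_{v\in V}2d(v)-c(H)\Bigr),
\]
which equals $(1-\frac1Q)c(H)+R$. By Corollary~\ref{cor:key} and $R\le\OPT$, this
is at most
\[
\Bigl(2-\frac2Q\Bigr)\OPT+\frac RQ\le\Bigl(2-\frac1Q\Bigr)\OPT.
\]
\end{proof}

\subsection{Splittable demands}\label{sec:split}

Lay the demands out on the real line in the order of $H$. That is, client $v_j$
gets the interval
$I_{v_j}=[\,q_{v_1}+\dots+q_{v_{j-1}},\ q_{v_1}+\dots+q_{v_j})$. Fix a spacing
$\sigma\in(0,1]$ and an offset $\theta\in[0,\sigma)$. The points of
$\theta+\sigma\mathbb Z$ are called \emph{marks}. Let $N_v$ be the number of marks
in $I_v$. If $\theta$ is uniformly random, then
\begin{equation}\label{eq:marks}
\mathbb E(N_v)=q_v/\sigma .
\end{equation}
The numbers $N_v$ change only when $\theta$ passes an end of an interval modulo
$\sigma$. Hence the best offset can be found by trying $O(n)$ values.

Walk along $H$, and at each client $v$ insert $N_v$ round trips to the depot, one
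for each mark in $I_v$. The visits to the depot divide this walk into tours. These
tours correspond to the pieces into which the marks divide $[0,\sum_vq_v)$, and
each tour delivers the demand lying in its piece. Every tour has load at most
$\sigma$, and the total cost is
\begin{equation}\label{eq:cut}
c(H)+\sum_{v\in V}2d(v)N_v.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii). ]
Take $\sigma=1$. By (\ref{eq:marks}), (\ref{eq:cut}), and
Corollary~\ref{cor:key}, the best offset gives cost at most
$c(H)+R\le2\,\OPT$. Identical full tours to a single client are listed once, with
their multiplicity, so the output has polynomial size.
\end{proof}

\subsection{Unsplittable demands}\label{sec:unsplit}

Fix a rational constant $\delta\in(0,\frac12]$. Let $L=\{v:q_v>\delta\}$ be the
set of \emph{large} clients. The other clients are \emph{small}.

\begin{lemma}[\cite{FMRS22}]\label{lem:tank}
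For every $X\subseteq V$, one can compute in polynomial time an unsplittable
solution for the clients in $X$, of cost at most
\[
c(H)+\frac{R(X\setminus L)+2R(X\cap L)}{1-\delta}.
\]
\end{lemma}
\begin{proof}
Assume $X\ne\emptyset$. Shortcut $H$ to $X$, and use the construction of
Section~\ref{sec:split} with $\sigma=1-\delta$. A client without a mark is already
served by one tour. A small client with a mark is served entirely by the tour that
ends at its first mark. Each tour receives extra load from at most one client in
this way, so its load stays at most $\sigma+\delta=1$. A large client $v$ with a
mark is served by a new tour of its own, which costs $2d(v)\le2d(v)N_v$. The bound
now follows from (\ref{eq:marks}) and (\ref{eq:cut}).
\end{proof}

Let $\mathcal K$ be the family of nonempty subsets of $L$ with total demand at
most $1$. Each $K\in\mathcal K$ has fewer than $1/\delta$ clients. So we can list
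$\mathcal K$ in polynomial time, together with the minimum cost $c_K$ of a tour on
each $K$. Consider the linear program
\[
\begin{array}{rll}
\text{({\bf L.P.})}\quad\text{minimize}: & \sum_{K\in\mathcal K}c_Kx_K & \\[2pt]
\text{subject to}: & \sum_{K\ni v}x_K\ge1 & \forall\, v\in L\\[2pt]
 & x_K\ge0 & \forall\, K\in\mathcal K.
\end{array}
\]
Shortcut each tour of an optimal solution to the large clients that it serves.
This shows that the optimal value of (L.P.) is at most $\OPT$.
\medskip

\begin{proof}[Proof of Theorem \ref{thm:main}(iii). ]
Let $x^*$ be an optimal solution of (L.P.), and fix a rational
$\gamma\in[\ln2,\ln2+\delta]$. Select each $K\in\mathcal K$ independently with
probability $\min\{1,\gamma x_K^*\}$. Every client in a selected set is served by
the tour of one such set. Let $X$ be the set of the remaining clients, and serve
them by Lemma~\ref{lem:tank}. The total cost is at most
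\begin{equation}\label{eq:est}
\sum_{K\text{ selected}}c_K+c(H)+\frac{R(V\setminus L)+2R(X\cap L)}{1-\delta}.
\end{equation}
A large client belongs to $X$ with probability at most $e^{-\gamma}\le\frac12$.
By Corollary~\ref{cor:key} and $R\le\OPT$, the expectation of (\ref{eq:est}) is
at most
\[
\gamma\,\OPT+2\,\OPT-R+\frac R{1-\delta}\le(2+\ln2+3\delta)\,\OPT.
\]
Its conditional expectation, given the decisions on some of the sets, is an
explicit sum of products. So we can make the decisions one at a time without
increasing it. Choosing $\delta\le\varepsilon/3$ finishes the proof.
\end{proof}

\section{The min-max $k$-TSP}\label{sec:minmax}

The algorithm of \cite{FHK78} cuts a Hamiltonian tour into $k$ pieces and joins
the ends of each piece to the depot. Pieces far from the depot are the expensive
ones. We therefore stretch the metric at large depth, and apply
Theorem~\ref{thm:tour} in the stretched metric.

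Let $\Lambda^*$ be the optimal value, and let $d_{\max}=\max_vd(v)$. We may assume
$d_{\max}>0$ and $k\le n$. Since $2d_{\max}\le\Lambda^*\le2nd_{\max}$, we can try
all relevant values $\Lambda=2d_{\max}(1+\eta)^i$ with $i\ge1$, where $\eta>0$ is
a small rational constant. One of them satisfies
$\Lambda^*\le\Lambda\le(1+\eta)\Lambda^*$. We analyse this one, and scale the costs
so that $\Lambda=1$. Then all depths are at most $\frac1{2(1+\eta)}$.

\subsection{A stretched metric}

For $0\le x<\frac12$, define
\[
\omega(x)=(1-2x)^{-1/3},\qquad
\Omega(x)=\int_0^x\omega(y)\,dy=\tfrac34\bigl(1-(1-2x)^{2/3}\bigr).
\]
View each edge $(u,v)$ as a segment of length $c(u,v)$, along which the depth
varies linearly from $d(u)$ to $d(v)$. For a walk $W$, which may begin and end
inside edges, let $\hat c(W)$ be the integral of $\omega(\text{depth})$ along $W$.
The depth changes at rate at most one. Consequently:
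\begin{itemize}
\item[$(*)$] If $g\ge0$ is continuous and $W$ runs between the depths $x\le x'$,
then the integral of $g(\text{depth})$ along $W$ is at least $\int_x^{x'}g(y)\,dy$.
\end{itemize}

For each edge $e$, compute a rational number between $\hat c(e)$ and
$(1+\eta)\hat c(e)$. This takes polynomial time, because the depths are bounded
away from $\frac12$. Let $c'$ be the shortest-path metric of these numbers. By
$(*)$, we have $c'(r,v)\ge\Omega(d(v))$ for every client $v$.

\begin{lemma}\label{lem:stretched}
One can compute a closed walk $W$ through $r$ that visits all clients and has
$\hat c(W)\le(\frac95+3\eta)k$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be an optimal solution. Consider $C\in\mathcal C$, let $D$ be its
largest depth, and put $p=(1-2D)^{1/3}$. The tour runs between the depths $0$ and
$D$ twice. Apply $(*)$ to $g=\omega(D)-\omega$ on $[0,D]$, and use $c(C)\le1$.
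This gives
\[
\hat c(C)\le\omega(D)\,c(C)-2\int_0^D\bigl(\omega(D)-\omega(y)\bigr)dy
\le(1-2D)\omega(D)+2\Omega(D)=\tfrac12(3-p^2).
\]
Hence $c'(C)\le\frac12(3-p^2)+\frac32\eta$. By Lemma~\ref{lem:span}(i), the span
of $C$ in the metric $c'$ satisfies $\spn'(C)\ge2\Omega(D)=\frac32(1-p^2)$.

Compute two Hamiltonian tours in the metric $c'$. The first comes from
Christofides' $\frac32$-approximation algorithm \cite{Chr76}, and costs at most
$\frac32\sum_Cc'(C)$. The second comes from Theorem~\ref{thm:tour}. Average the
two bounds with the weights $\frac25$ and $\frac35$. The cheaper of the two tours
has $c'$-cost at most
\[
\sum_{C\in\mathcal C}\Bigl(\tfrac95c'(C)-\tfrac35\spn'(C)\Bigr).
\]
There are at most $k$ terms, and each is at most
$\frac9{10}(3-p^2)+\frac{27}{10}\eta-\frac9{10}(1-p^2)\le\frac95+3\eta$. To obtain
$W$, replace each edge of the cheaper tour by the shortest path that defines its
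$c'$-cost.
\end{proof}

\subsection{Cutting the walk}

\begin{lemma}\label{lem:piece}
Let $P$ be a walk with $\hat c(P)\le\frac95+3\eta$, whose ends have depths $x_1$
and $x_2$. Then $x_1+c(P)+x_2\le2.425+3\eta$.
\end{lemma}
\begin{proof}
Let $x$ be the smallest depth on $P$. Put $p=(1-2x)^{1/3}=1/\omega(x)\le1$ and
$p_i=(1-2x_i)^{1/3}$. Split $P$ at a point of depth $x$, and apply $(*)$ to both
parts with $g=\omega-\omega(x)$. We get
\[
\hat c(P)-\omega(x)c(P)\ge\sum_{i=1}^2
\bigl(\Omega(x_i)-\Omega(x)-\omega(x)(x_i-x)\bigr).
\]
Multiplying by $p$ and rearranging,
\begin{align*}
x_1+c(P)+x_2
&\le p\,\hat c(P)+\sum_{i=1}^2\Bigl(2x_i-x-p\bigl(\Omega(x_i)-\Omega(x)\bigr)\Bigr)\\
&=p\,\hat c(P)+\sum_{i=1}^2\Bigl(\tfrac12-\tfrac14p^3+\tfrac34p\,p_i^2-p_i^3\Bigr).
\end{align*}
Over $p_i\ge0$, the expression $\frac34p\,p_i^2-p_i^3$ is largest at $p_i=p/2$,
where it equals $p^3/16$. So the right-hand side is at most
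$1+\frac95p-\frac38p^3+3\eta$. This is increasing for $p\in[0,1]$, and its value
at $p=1$ is $2.425+3\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minmax}. ]
Cut the walk of Lemma~\ref{lem:stretched} into $k$ pieces of equal $\hat c$-value.
For each piece $P$ that contains a client, go from $r$ to its first client, follow
$P$ to its last client, and return to $r$. The depth changes at rate at most one,
so this costs at most $x_1+c(P)+x_2$, where $x_1,x_2$ are the depths of the ends of
$P$. After shortcutting and undoing the scaling, Lemma~\ref{lem:piece} shows that
every tour costs at most $(2.425+3\eta)(1+\eta)\Lambda^*$. We take $\eta$ small
enough and return the best solution over all values of $\Lambda$.
\end{proof}

\section{A tight example}\label{sec:tight}

The analysis in Section~\ref{sec:unit} cannot be improved for the algorithm as
stated. Take a star with center $r$ and $Q$ edges of unit cost. Place a block of
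$Q$ clients at each leaf, and $Q$ further clients at the center. Clients at the
same place have distance zero. Then $\OPT=2Q$.

Choose a spanning tree and one single line in each block, and a single line for
each client at the center. This is a parity base of weight $2Q$. It has minimum
weight by Lemma~\ref{lem:lower}, since every Hamiltonian tour costs at least $2Q$.
The algorithm may concatenate its closed walks so that blocks alternate with
clients at the center. Then the blocks start at pairwise distinct positions modulo
$Q$. Every offset leaves one block intact and cuts each of the others in two. The
cost is $2(2Q-1)=(2-\frac1Q)\OPT$.

Here $H$ is an optimal Hamiltonian tour, and the whole loss comes from the
cutting. Our parity base takes no account of how the load is distributed among
its closed walks. We leave open whether controlling these loads leads to a factor
below $2$ for unbounded capacity.

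\end{document}
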